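# The spontaneous magnetization of every periodic planar Ising model is algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Onsager–Yang theorem to ferromagnetic Ising models on arbitrary doubly periodic planar graphs. At every vertex, the spontaneous magnetization is an algebraic function of the Boltzmann weights. It equals $D^{1/8}F$, where $D$ is the polynomial defining the critical surface and $F$ is positive and analytic across that surface. The proof abelianizes a block Toeplitz determinant and expresses it through theta functions of a spectral curve.

## 1. Introduction

Let $G$ be a connected, locally finite plane graph whose faces are bounded discs, invariant under a rank-two lattice $\Lambda$ of translations. Consider the Ising model on $G$ with $\Lambda$-periodic couplings $J_e>0$. Put
$$y=(y_e)=(e^{-2\beta J_e})\in(0,1)^{\mathcal E},\qquad M_v(y)=\langle\sigma_v\rangle^+ ,$$
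where $\mathcal E$ is the edge set of $G/\Lambda$. Define
$$D(y)=\sum_{\Gamma}\pm\prod_{e\in\Gamma}y_e .$$
The sum is over the even subgraphs of the dual graph $G^*/\Lambda$, and the sign is $+$ exactly when $\Gamma$ is null-homologous mod 2. Cimasoni and Duminil-Copin proved that $D$ has the sign of $\beta-\beta_c$ [CD, Theorem 1.1 and Corollary 3.4]. So the ordered phase is $\Omega=\{D>0\}$.

### Previous results

On the square lattice, $M=(1-\sinh^{-4}2\beta J)^{1/8}$. This was announced by Onsager and derived by Yang [Y]; see [MPW] for the Toeplitz determinant approach. Exact formulas are also known for other special lattices, notably Baxter's checkerboard and Z-invariant models [Ba, CIM].

For general periodic couplings, the critical point was found by Li [L] on $\mathbb Z^2$ and in [CD] on all graphs. Li also expressed spin correlations as block Toeplitz determinants. The limit of such a determinant is Widom's operator determinant, for which there is no general evaluation.

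The strongest general results come from Chelkak's s-embeddings [Ch]. Mahfouf proved conformal invariance of critical spin correlations on periodic graphs [M1]. He also derived that the near-critical exponents agree with those of the square lattice [M2]. For the magnetization, this reads $M_v=(\beta-\beta_c)^{1/8+o(1)}$.

### New results

**Theorem 1.** Let $G$ be as above and let $v$ be any vertex.

**(a)** There is a nonzero polynomial $R_v\in\mathbb Q[y,X]$ with $R_v(y,M_v(y))=0$ on $\Omega$.

**(b)** On $\Omega$ we have
$$M_v(y)=D(y)^{1/8}F_v(y),$$
where $F_v$ is real-analytic and strictly positive on a neighbourhood of $\{D\ge0\}$ in $(0,1)^{\mathcal E}$.

**(c)** Suppose that $v$ lies on a periodic simple bi-infinite path, as every vertex does when $G$ is 2-connected. Let $A_y(z)$ be the matrix Laurent polynomial (9) below. Then
$$M_v(y)^2=\lim_{\delta\to0}\left|\frac{\theta[n/2,0](t)}{\theta(t)}\right| .$$
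Here $\theta,t,n$ are the data of Theorem 5 for the spectral curve of $A_y+\delta B$, with $B$ generic. For any other vertex, $M_v$ is a rational function of $y$ times the magnetization at a vertex on such a path.

The perturbation in (c) smooths the spectral curve of $A_y$, which is usually singular.

**Corollary 2.** For fixed couplings and $\beta$ slightly above $\beta_c$, there is a convergent expansion
$$M_v=(\beta-\beta_c)^{1/8}\sum_{j\ge0}m_j(\beta-\beta_c)^j,\qquad m_0>0 .$$
If the $J_e$ are rational, then $m_0$ is an algebraic number.

The value $1/8$ of the exponent is not new, although our proof of it is independent of [M1, M2]. To my knowledge, the following are new for general periodic graphs: the algebraicity, the exact formula, the existence of the critical amplitude $m_0$, and the absence of logarithmic or other non-analytic corrections at every order.

### Method

We use the abelianization of Bertola [Be]. Vector-valued functions of $z$ are regarded as scalar sections of a line bundle of degree $g-1$ without cohomology on a branched cover. A matrix weight becomes a scalar weight, and the Cauchy kernel becomes the Szegő kernel.

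We show that for the Ising model the scalar weight takes only the values $\pm1$. It therefore twists the line bundle by a **2-torsion point** of the Jacobian. This gives the algebraicity. The factor $D^{1/8}$ comes from the lowest term of a theta series with half-integer characteristic.

Theorem 5 belongs to a known family of theta formulas for tau functions and Widom constants [SW, K, Ca, IMM]. We prove it in the form we need. Sections 2–4 concern Toeplitz operators only, and Sections 5–6 apply them to the Ising model.

## 2. Abelianizing the Widom constant

Fix $r\ge2$ and $d\ge1$. Let $\mathcal A$ be the space of $r\times r$ Laurent polynomials $A(z)=\sum_{|k|\le d}A_kz^k$, and let $\mathbb T$ be the unit circle. Call $A$ *admissible* if $A(z)$ has no eigenvalue in $i\mathbb R$ for $z\in\mathbb T$. In that case let $\Pi(z)$ be its spectral projection for the left half-plane, and put
$$\Phi=\operatorname{sign}A=I-2\Pi .$$

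Write $L^2(\mathbb T,\mathbb C^r)=\mathcal H_+\oplus\mathcal H_-$ for the splitting into nonnegative and negative Fourier modes. Let $Q$ be the projection onto $\mathcal H_+$. Put $T(\Phi)=Q\Phi|_{\mathcal H_+}$, and let $T_N(\Phi)$ be its section with $N\times N$ blocks.

Since $\Phi$ is analytic near $\mathbb T$, the commutator $[Q,\Phi]$ is trace class. Hence
$$E(A)=\det\big(T(\Phi)^2\big)$$
is defined, and it is holomorphic on the open set of admissible $A$. As $\Phi^2=I$, Widom's theorem [W] states that
$$\det T_N(\Phi)/(\det\Phi)^N\longrightarrow E(A). \tag{1}$$

**Lemma 3.** Locally, $E$ is the square of a holomorphic function.

*Proof.* The spectrum of $T=T(\Phi)$ accumulates only at $\pm1$. Choose a circle about $1$, of radius less than $1$, that avoids it. Let $j(x)=1$ inside the circle and $j(x)=-1$ outside. Then $xj(x)-1=(x^2-1)k(x)$, where $k=1/(1+x)$ inside and $k=1/(1-x)$ outside. So $Tj(T)-I$ is trace class and locally holomorphic in $A$. Finally, $E=\det(Tj(T))^2$. ∎

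### The spectral curve

The curve $C=\{\det(\lambda-A(z))=0\}$ lies in the total space of the line bundle $\mathcal O(d\cdot0+d\cdot\infty)$ on $\mathbb P^1$. It is compact, and the projection $\pi:C\to\mathbb P^1$ has degree $r$. "Generic" means outside a proper algebraic subset.

**Lemma 4.**

(a) If $C$ is smooth, or has a single node as its only singularity, then $C$ is irreducible.

(b) For generic $A\in\mathcal A$, the curve is smooth.

(c) Fix a 2-plane $V\subset\mathbb C^r$. For generic $A$ satisfying $A(1)V=0$, the curve is smooth away from $(z,\lambda)=(1,0)$.

*Proof.* (a) By the resultant, components of degrees $r_1,r_2$ would meet with total multiplicity $2dr_1r_2\ge2$.

(b) Being singular at a given point $(z,\lambda)$ is a condition of codimension at least 3 on the 1-jet of $A$ at $z$. Indeed, corank at least 2 has codimension 4. In corank 1, a double eigenvalue imposes two conditions on $A(z)$, and $\operatorname{tr}(\operatorname{adj}(\lambda-A)A')=0$ is a nontrivial condition on $A'(z)$. The jet can be prescribed freely, and $(z,\lambda)$ has only two parameters.

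(c) The jet at any $z\ne1$ is still free, since $2d\ge2$. Over $z=1$, the remaining $r-2$ eigenvalues are generically simple and nonzero. ∎

Let $A$ be admissible, with $C$ smooth of genus $g$. By the spectral correspondence [BNR], $\mathcal F=\operatorname{coker}(\lambda-A)$ is a line bundle on $C$ with $\pi_*\mathcal F=\mathcal O^r$, and $A$ acts as multiplication by $\lambda$. Put
$$L=\mathcal F(-\pi^*\infty).$$
Then $\pi_*L=\mathcal O(-1)^r$. So $L$ has degree $g-1$ and no cohomology.

Choose a symplectic homology basis $a_j,b_j$. Let $\omega=(\omega_j)$ be the normalized differentials and $\tau$ the period matrix. Write
$$\theta[a,0](t)=\sum_{k\in\mathbb Z^g+a}e^{\pi i\,k\cdot\tau k+2\pi i\,k\cdot t},\qquad \theta=\theta[0,0].$$
We identify divisor classes of degree zero with points of the Jacobian. Let $\kappa$ be Riemann's theta characteristic. Thus $2\kappa=K_C$, and a class $\xi$ of degree $g-1$ is effective exactly when $\theta(\xi-\kappa)=0$.

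Put $t=L-\kappa$, so that $\theta(t)\ne0$. Let
$$c=\{(z,\lambda)\in C:\ |z|=1,\ \operatorname{Re}\lambda<0\},$$
oriented by $\mathbb T$. Any integral homology class is a multiple of a primitive one, so the basis can be chosen to satisfy either hypothesis of the next theorem.

**Theorem 5.** If $[c]=\sum m_ja_j$, then
$$E(A)=\frac{\theta(t+m/2)^2}{\theta(t)^2}. \tag{2}$$
If $[c]=\sum n_jb_j$, then
$$E(A)=\frac{\theta[n/2,0](t)^2}{\theta(t)^2}. \tag{3}$$

*Proof.* Replacing $A(z)$ by $A(\rho z)$, with $\rho$ near 1, changes neither $(C,L,[c])$ nor the determinants in (1). So we may assume that $\mathbb T$ contains no branch value of $\pi$.

*Step 1: a second derivative.* For small $\zeta$ put
$$g_\zeta=e^{\zeta\Pi},\quad T_\zeta=T(g_\zeta),\quad R_\zeta=T_\zeta^{-1}Qg_\zeta,\quad \widetilde R_\zeta=g_\zeta R_\zeta g_\zeta^{-1}=g_\zeta T_\zeta^{-1}Q .$$
The operator $R_\zeta$ is the projection onto $\mathcal H_+$ along $g_\zeta^{-1}\mathcal H_-$. It differs from $Q$ by a trace class operator. Differentiating gives
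$$R'=R\Pi(I-R),\qquad \widetilde R'=(I-\widetilde R)\Pi\widetilde R,$$
$$\frac{d}{d\zeta}\log\det(T_\zeta T_{-\zeta})=\operatorname{tr}_{\mathcal H_+}\big(R_\zeta\Pi-Q\Pi\widetilde R_{-\zeta}\big).$$
The last expression vanishes at $\zeta=0$. Differentiate again, using $\widetilde RQ=\widetilde R$ and $[g_\zeta,\Pi]=0$:
$$\frac{d^2}{d\zeta^2}\log\det(T_\zeta T_{-\zeta})=\mathcal V(\zeta)+\mathcal V(-\zeta),\qquad \mathcal V=\operatorname{tr}\big(R\Pi(I-R)\Pi R\big). \tag{4}$$

*Step 2: abelianization.* Vector functions on $\mathbb T$ are sections of $L$ on $\pi^{-1}\mathbb T$. The spaces $\mathcal H_+$ and $\mathcal H_-$ consist of the sections that extend holomorphically over $|z|<1$ and $|z|>1$, respectively. The matrix $\Pi$ becomes the indicator function of $c$.

Put $\zeta=2\pi i\alpha$. Reglue $L$ along $\pi^{-1}\mathbb T$ by identifying an outer section $f$ with the inner section $g_\zeta^{-1}f$. The resulting bundle $L_\alpha$ is $L$ twisted by the character $\gamma\mapsto e^{\pm2\pi i\alpha\,c\cdot\gamma}$. For $[c]=\sum(m_ja_j+n_jb_j)$, this means
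$$L_\alpha-\kappa=t\pm\alpha U,\qquad U=\oint_c\omega=m+\tau n .$$
The sign does not matter in (4).

For small $\alpha$ the bundle $L_\alpha$ has no cohomology. It therefore has a Szegő kernel $\mathcal S(p,q)$, normalized by $\mathcal S\sim dq/(q-p)$ on the diagonal. By the Plemelj formula, the integral
$$\frac1{2\pi i}\oint_{\pi^{-1}\mathbb T}\mathcal S(p,q)f(q)$$
equals $Rf$ inside and $-(I-R)f$ outside.

Let $c_1$ and $c_2$ be copies of $c$ pushed slightly inward and outward. For $f\in\mathcal H_+$ we obtain
$$R\Pi(I-R)\Pi f=-\frac1{(2\pi i)^2}\oint_{p\in c_2}\oint_{q\in c_1}\mathcal S(\cdot,p)\,\mathcal S(p,q)f(q).$$
This is an integral of rank-one operators, so
$$(2\pi i)^2\,\mathcal V=-\oint_{c_2}\oint_{c_1}\mathcal S(q,p)\,\mathcal S(p,q).$$

*Step 3: integration.* Fay's identity [F, Corollary 2.12] states that
$$-\mathcal S(q,p)\mathcal S(p,q)=\omega(p,q)+\sum_{j,k}(\partial_j\partial_k\log\theta)(L_\alpha-\kappa)\,\omega_j(p)\omega_k(q).$$
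Here $\omega(p,q)$ is the fundamental bidifferential. Its $a_j$-periods vanish and its $b_j$-periods are $2\pi i\,\omega_j$. Hence
$$(2\pi i)^2\,\mathcal V=2\pi i\,n\cdot U+(\partial_U^2\log\theta)(t\pm\alpha U).$$
Integrating (4) twice yields
$$\det(T_\zeta T_{-\zeta})=e^{2\pi i\alpha^2n\cdot U}\,\frac{\theta(t+\alpha U)\,\theta(t-\alpha U)}{\theta(t)^2}.$$
Both sides are entire in $\alpha$. At $\alpha=1/2$ we have $g_{\pm\zeta}=\Phi$. Formulas (2) and (3) now follow from the quasi-periodicity of $\theta$. ∎

## 3. Algebraicity

**Lemma 6.** Let $f$ be analytic on a connected open subset of $\mathbb R^N$ or $\mathbb C^N$. Suppose that $f(a)$ is algebraic over $\mathbb Q(a)$ for all $a$ in some nonempty open subset. Then $f$ satisfies a nonzero polynomial equation over $\mathbb Q$, and $f(a)$ is algebraic over $\mathbb Q(a)$ at every point of its domain.

*Proof.* The countably many closed sets $\{a:R(a,f(a))=0\}$, with $0\ne R\in\mathbb Q[a,X]$, cover an open set. By Baire's theorem one of them has interior. The corresponding equation then holds identically.

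Given any point $a$, choose a rational vector $u$ such that $R(a+su,X)$ is a nonzero polynomial in $(s,X)$. Divide it by the largest possible power of $s$, substitute $X=f(a+su)$, and let $s\to0$. This gives a nonzero equation for $f(a)$ over $\mathbb Q(a)$. ∎

**Proposition 7.** For every admissible $A$, the number $E(A)$ is algebraic over the field generated by the coefficients of $A$.

*Proof.* By Lemmas 4 and 6 we may assume that $C$ is smooth. Let $k\subset\mathbb C$ be the algebraic closure of the field in question. Use (2), and let $\eta=m/2$, a 2-torsion point of the Jacobian. The function
$$f(\xi)=\frac{\theta(\xi-\kappa+m/2)^2}{\theta(\xi-\kappa)^2}$$
is single-valued, hence rational, on $\operatorname{Pic}^{g-1}(C)$. If $\Theta$ is the divisor of effective classes, then
$$\operatorname{div}f=2(\Theta-\eta)-2\Theta,\qquad f(\xi)f(\xi+\eta)=1 .$$

The objects $C,\Theta,\eta,L$ are all defined over $k$. The first identity therefore gives $f=\mu f_0$, with $\mu\in\mathbb C^*$ and $f_0$ defined over $k$. The second gives $\mu^2\in k$. Hence $E(A)=f(L)\in k$. ∎

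## 4. The Widom constant at a conical point

**Proposition 8.** Let $A_{\varepsilon,s}\in\mathcal A$ be holomorphic in $(\varepsilon,s)$ near $0\in\mathbb C\times\mathbb C^l$. Put $\Delta(z,\lambda,\varepsilon)=\det(\lambda-A_{\varepsilon,0}(z))$. Assume:

1. A fixed 2-plane $V$ is annihilated by $A_{0,s}(1)$ for all $s$.
2. The only zero of $\Delta(\cdot,\cdot,0)$ on $\mathbb T\times i\mathbb R$ is $(1,0)$.
3. Up to terms of order three, $\Delta(e^{i\varphi},i\xi,\varepsilon)$ is a nonzero multiple of a real positive definite quadratic form in $(\varphi,\xi,\varepsilon)$.

Then $A_{\varepsilon,s}$ is admissible for small $s$ and small $\varepsilon>0$. For these parameters,
$$E(A_{\varepsilon,s})=\varepsilon^{1/2-2k_0}\,h(\varepsilon,s)^2,$$
where $k_0\geq0$ is an integer and $h$ is holomorphic near $0$.

The limiting curve may have other singularities. We remove them by a perturbation, compute there, and return by Cauchy's formula.

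### Step 1: perturbation

Choose a generic $B\in\mathcal A$ with $B(1)V=0$. For $u=(\varepsilon,s,\delta)$ put $A_u=A_{\varepsilon,s}+\delta B$. Let $\Delta_u$ be its characteristic polynomial and $C_u$ its spectral curve.

By assumption 1, $\Delta_u$ vanishes to second order at $(z,\lambda,\varepsilon)=(1,0,0)$ for all $s,\delta$. Thus
$$\Delta_u-\Delta=O\big((|s|+|\delta|)(\varphi^2+\xi^2+\varepsilon^2)\big)$$
for real $\varphi,\xi,\varepsilon$. By assumptions 2 and 3 and compactness, there is $\rho>0$ such that $A_u$ is admissible for small $\varepsilon>0$, small complex $s$, and $|\delta|<2\rho$.

Take $\rho$ small enough that the Hessians of $\Delta_u$ at $(1,0,0)$, both in $(z,\lambda)$ and in $(z,\lambda,\varepsilon)$, stay nondegenerate. By Lemma 4 we can also arrange that, for $|\delta|=\rho$, the curve $C_{(0,0,\delta)}$ is irreducible and its only singularity is the node $(1,0)$.

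In Steps 2–4 we fix $\delta_1$ with $|\delta_1|=\rho$, and let $u$ range over a small polydisc centred at $(0,0,\delta_1)$.

### Step 2: periods

The critical value of $\Delta_u$ near the node is $\varepsilon^2$ times a unit, because both Hessians are nondegenerate. By the Morse lemma with parameters, there are local coordinates in which $C_u$ is
$$x_1x_2=\varepsilon^2 .$$
In particular $C_u$ is smooth for $\varepsilon\ne0$.

At $\varepsilon=0$ the two branches through the node are $\lambda=k_\pm\varphi+O(\varphi^2)$, where $z=e^{i\varphi}$. By assumption 3, the real parts of $k_\pm$ are nonzero and of opposite signs when $s=\delta=0$. This persists if $\rho$ is small.

Hence, for small $\varepsilon>0$, the cycle $c$ enters the neck once along one branch and leaves it once along the other. Its intersection number with the vanishing cycle is $\pm1$. We may therefore choose a symplectic basis in which $a_1$ is the vanishing cycle, $b_1=[c]$, and the other cycles avoid the neck. Label the coordinates so that $a_1$ is a positively oriented circle in $x_1$. Continue this basis over the universal cover of $\{\varepsilon\ne0\}$.

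We use the standard description of a nonseparating degeneration [F, Chapter III]. Away from the node, the $\omega_j$ are holomorphic in $u$, including at $\varepsilon=0$. There $\omega_2,\dots,\omega_g$ become the normalized differentials of the normalization. In the neck,
$$\omega_j=\frac{\delta_{j1}}{2\pi i}\frac{dx_1}{x_1}+f_j(x_1,u)\,dx_1+\tilde f_j(x_2,u)\,dx_2 \tag{5}$$
with $f_j,\tilde f_j$ holomorphic. Consequently $\tau_{11}-\frac{\log\varepsilon}{\pi i}$ and all other entries of $\tau$ are holomorphic in $u$.

Let $\mathbf e=(1,0,\dots,0)$. The term with index $k$ in a theta series is $\varepsilon^{k_1^2}$ times a holomorphic function. For $k_1\in\mathbb Z+\frac12$ we have $k_1^2\in\frac14+\mathbb Z_{\ge0}$. Therefore
$$\theta(t)\quad\text{and}\quad\varepsilon^{-1/4}\,\theta[\mathbf e/2,0](t)\quad\text{are holomorphic in }(t,u). \tag{6}$$
At $\varepsilon=0$, the first function equals the theta function of the normalization at $(t_2,\dots,t_g)$. This is the constant 1 if $g=1$.

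### Step 3: the theta characteristic

Call a family of points of $\operatorname{Jac}(C_u)$, $\varepsilon\neq0$, *regular* if it has a lift to $\mathbb C^g$ that is holomorphic on the whole polydisc. Write $\equiv$ for equality modulo regular families. A holomorphic family of degree-zero divisors that avoids the node is regular.

Put $\ell=\frac{\log\varepsilon}{2\pi i}\mathbf e$. Since $\tau\mathbf e$ is a period, $2\ell\equiv0$. Fix a holomorphic section $p_0(u)\in C_u$ away from the node. We claim that
$$\kappa-(g-1)p_0\equiv\ell . \tag{7}$$

By (5), the divisor of $\omega_1$ avoids the node. So twice the left side of (7) is regular, and the left side itself is a regular family plus a half-period. It is thus equivalent to $0$ or to $\ell$.

Suppose it were regular. Take any sections $p_1,\dots,p_{g-1}$ away from the node, and let $\varepsilon\to0$ in the identity $\theta(\sum p_j-\kappa)=0$. The theta function of the normalization would then vanish on a translate of the Abel image of all such divisors. The normalization has genus $g-1$, so this image is dense by Jacobi inversion. This is impossible, which proves (7).

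### Step 4: the line bundle

Near the node, holomorphic row and column operations reduce $\lambda-A_u$ to $I_{r-2}\oplus N$. The $2\times2$ matrix $N$ vanishes at the node whenever $\varepsilon=0$.

At the centre of the polydisc, the linear part of $N$ is $x_1N_1+x_2N_2$, and its determinant is a nonzero multiple of $x_1x_2$. So $N_1$ and $N_2$ have rank one, and constant row and column operations make the linear part $\operatorname{diag}(x_1,x_2)$.

A constant vector in $\mathbb C^r$ defines a section of $\mathcal F$. Near the node it is represented by a holomorphic $\mathbb C^2$-valued function $\psi$. Choose the vector so that both components of $\psi$ are nonzero at the node. On a smooth fibre $N$ has rank one, so the zero divisor of the section is locally defined by
$$\operatorname{adj}(N)\,\psi=0 .$$

The linear part of this system is $(x_2\psi_1,\,x_1\psi_2)$. By the implicit function theorem it has exactly one solution $p(u)$ near the node, and this solution is simple and holomorphic in $u$. It lies on $C_u$, because $\psi\ne0$ forces $\det N=0$. It equals the node when $\varepsilon=0$.

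Thus $x_1(p)$ and $x_2(p)$ are both divisible by $\varepsilon$, and their product is $\varepsilon^2$. Each is therefore $\varepsilon$ times a unit. By (5), $p-p_0\equiv\ell$.

The other zeros of the section avoid the node, and so does $\pi^*\infty$. Hence $L-(g-1)p_0\equiv\ell$. Together with (7), this shows that $t=L-\kappa$ is regular.

By (6), $\theta(t(u))$ is holomorphic. It does not vanish for $\varepsilon\ne0$, so it is a power of $\varepsilon$ times a unit. Formula (3), with $n=\mathbf e$, now shows that
$$f(u):=\varepsilon^{2k_0-1/2}E(A_u)$$
extends from $\varepsilon>0$ as the square of a holomorphic function near $(0,0,\delta_1)$, provided $k_0$ is large. By compactness, one $k_0$ works for all $|\delta_1|=\rho$.

### Step 5: removing the perturbation

For fixed small $\varepsilon>0$, the function $f(\varepsilon,\cdot,\cdot)$ is locally a square by Lemma 3. Its domain $\{|s|\text{ small},\,|\delta|<2\rho\}$ is simply connected, so it has a holomorphic square root $f_\varepsilon^{1/2}$ there.

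If $f$ vanishes for all small $\varepsilon$, take $h=0$. Otherwise, use one nonzero $f_\varepsilon^{1/2}$ to fix the signs of the local square roots from Step 4. They then glue to a holomorphic function $\tilde h(u)$ near $\{(0,0)\}\times\{|\delta|=\rho\}$. For every small $\varepsilon>0$ we have $\tilde h(\varepsilon,\cdot,\cdot)=\pm f_\varepsilon^{1/2}$. Define
$$h(\varepsilon,s)=\frac1{2\pi i}\oint_{|\delta|=\rho}\tilde h(\varepsilon,s,\delta)\,\frac{d\delta}{\delta}.$$
This function is holomorphic near $0$. By Cauchy's formula, $h(\varepsilon,s)^2=f(\varepsilon,s,0)$ for $\varepsilon>0$. This proves Proposition 8. ∎

## 5. The magnetization as a Widom constant

### Reduction to a periodic path

Let $\gamma$ be a lift of a simple noncontractible cycle of $G/\Lambda$. If $v\notin\gamma$, Menger's theorem leaves two cases.

- Two paths join $v$ to $\gamma$ and meet only at $v$. Reroute $\gamma$ through them, and repeat this detour with a large period. The result is a periodic simple path through $v$.
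- Some vertex separates $v$ from $\gamma$. Let $v'$ be the last such vertex along a simple path from $v$ to $\gamma$. Then $v'$ lies on $\gamma$ or falls under the first case. Since $G$ is one-ended, $v$ lies in a finite subgraph $G_0$ attached to the rest of $G$ only at $v'$. Hence $M_v=\langle\sigma_v\sigma_{v'}\rangle_{G_0}M_{v'}$, and the first factor is a positive rational function of $y$.

So we may assume that $v\in\gamma$, where $\gamma$ is simple and invariant under a nonzero $e_1\in\Lambda$. Choose $e_2\in\Lambda$ so that the paths $\gamma+ke_2$ are disjoint. We replace $\Lambda$ by $\mathbb Ze_1+\mathbb Ze_2$, and return to the original lattice at the end.

### Kac–Ward matrices

Draw $G^*$ periodically, with polygonal edges whose corners are rational. For oriented edges $e,e'$ of $G^*$, let $\alpha(e,e')$ be the total turning angle from a marked point of $e$ to a marked point of $e'$. Write $\bar e$ for the reverse of $e$. Define
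$$\mathbf K(e,e')=\delta_{e,e'}-y_e\,e^{i\alpha(e,e')/2}\,\mathbf 1[e'\text{ starts where }e\text{ ends},\ e'\ne\bar e].$$
The phases are algebraic numbers. For $e,e'$ in a fundamental domain put
$$K(z,w)_{e,e'}=\sum_{j,k}\mathbf K(e,e'+je_1+ke_2)z^jw^k,\qquad P=\det K .$$

We use the following published facts. (Subdividing edges reduces polygonal edges to the straight ones of [CD].)

- **(K1)** [CD, Proposition 2.1]. For $\chi\in\{\pm1\}^2$ we have $P(\chi)=Z_\chi(y)^2$, where $Z_\chi$ is a polynomial with constant term 1. Moreover $Z_{(1,1)}=D$, and $\frac14\sum_\chi Z_\chi$ is the generating polynomial of the null-homologous even subgraphs.
- **(K2)** [CD, Section 2 and Lemma 4.2]. We have $P(z,w)=P(z^{-1},w^{-1})$, and $P>0$ on $\mathbb T^2\setminus\{(1,1)\}$.
- **(K3)** [CD, Section 3; KO; MR]. The curve $P=0$ is a possibly singular Harnack curve. Its singularities in $(\mathbb C^*)^2$ are real ordinary double points.

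In particular, when $D(y)=0$, the function $P(e^{i\varphi},e^{i\varphi'})$ has a positive definite Hessian at the origin.

By Griffiths' inequality, $\Omega$ is preserved by decreasing coordinates. Equivalently, $\{D\le0\}$ is preserved by increasing them.

**Lemma 9.** Suppose $D(y^c)=0$. Then all $\partial_eD(y^c)\le0$, and they are not all zero. Moreover, $\dim\ker K(1,1)=2$ at $y^c$.

*Proof.* The inequalities follow from monotonicity. Since $D$ is affine in each variable, we can write $D(y^c+u)=\sum_Id_I\prod_{e\in I}u_e$. Choose $I$ minimal with $d_I\ne0$. On the coordinate subspace indexed by $I$, the polynomial is the single monomial $d_I\prod_{e\in I}u_e$.

Fix $e\in I$. This monomial vanishes when $u_e=0$, so it is nonpositive whenever $u_e>0$. If $|I|\ge2$, changing the sign of another coordinate gives a contradiction. Hence $|I|=1$.

For the kernel we use the skew-symmetric form of the Kac–Ward matrix [CCK]. Let $\eta_e$ be a square root of the unit tangent at the marked point of $e$. Then $e^{i\alpha(e,e')/2}=\pm\eta_{e'}/\eta_e$ and $\eta_e/\eta_{\bar e}=\pm i$. It follows that the matrix
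$$\eta_e\,y_e^{-1}K(1,1)_{\bar e,e'}\,\overline{\eta_{e'}}$$
is Hermitian and purely imaginary, hence skew-symmetric. Its size is even, so its kernel has even dimension. This dimension is positive because $P(1,1)=0$. It is at most 2 because $P$ vanishes there only to order two. ∎

### The symbol

The paths $\gamma+ke_2$ cut the plane into strips. Number them consecutively so that $\gamma$ separates strips 0 and 1. For an oriented dual edge $e$, let $\nu(e)\in\{0,\pm1\}$ be the change of strip number along $e$. Define the *row* of $e$ as the smaller strip number of its two endpoints.

Let $S$ be the set of oriented dual edges crossing the part of $\gamma$ from $v$ to $v+e_1$, and put $r=|S|$. Choose a fundamental domain that consists of edges of row 0 and contains $S$. In this domain, $\nu\ne0$ exactly on $S$. We regard $\nu$ as a diagonal matrix, and also write $\nu$ for its restriction to $S$. Define
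$$H(z)=\nu\Big(2\big(K(z,-1)^{-1}\big)_{SS}-I\Big),\qquad A_y(z)=P(z,-1)\,H(z). \tag{9}$$
Then $A_y$ is a Laurent polynomial in $z$ with coefficients in $\overline{\mathbb Q}[y]$. By (K2), the factor $P(z,-1)$ is positive on $\mathbb T$.

**Lemma 10.** Let $z\in\mathbb T$ and $\lambda=(w-1)/(w+1)$. Then
$$P(z,-1)\det(\lambda-H)=(\lambda^2-1)^{r/2}P(z,w), \tag{10}$$
$$\nu\Big(2\big(K(z,w)^{-1}\big)_{SS}-I\Big)=(\lambda-H)^{-1}(\lambda H-I). \tag{11}$$
Also $\dim\ker H(z)=\dim\ker K(z,1)$.

*Proof.* Let $I_\pm$ be the coordinate projections onto $\{\nu=\pm1\}$. If $e'$ follows $e$, then the row of $e'$ minus the row of $e$ is $\mathbf 1[\nu(e)=1]-\mathbf 1[\nu(e')=-1]$. Hence
$$K(z,w)=w^{I_+}\big(w^{-\nu}-W(z)\big)w^{-I_-}$$
with $W$ independent of $w$.

Put $X_w=((w^{-\nu}-W)^{-1})_{SS}$. Definition (9) says that $X_{-1}=-\frac12(H+\nu)\nu$. The matrix $w^{-\nu}-W$ differs from its value at $w=-1$ only in the $SS$ block, where the difference is $1+w^{-\nu}=2\nu(\lambda+\nu)^{-1}$. We compute
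$$I+X_{-1}(1+w^{-\nu})=(\lambda-H)(\lambda+\nu)^{-1}.$$
This gives (10) and the statement about kernels. By the resolvent identity, it also gives
$$X_w=-\tfrac12(\lambda+\nu)(\lambda-H)^{-1}(H+\nu)\nu .$$

On $S$ we have $w^{I_-}(\lambda+\nu)=(1+\lambda)\nu$ and $w^{-I_+}=(1-\lambda\nu)/(1+\lambda)$. So the left side of (11) equals
$$\nu(2w^{I_-}X_ww^{-I_+}-I)=(\lambda-H)^{-1}(H+\nu)(\lambda-\nu)-\nu=(\lambda-H)^{-1}(\lambda H-I).\qquad∎$$

**Proposition 11.** For $y\in\Omega$, the matrix $A_y$ is admissible and
$$M_v(y)^4=E(A_y).$$

*Proof.* Here $P>0$ on all of $\mathbb T^2$, so (10) gives admissibility.

For a scalar $x\notin i\mathbb R$, the average of $(\lambda x-1)/(\lambda-x)$ over $w\in\mathbb T$ is $\operatorname{sign}\operatorname{Re}x$. To see this, evaluate at $w=0$ if $\operatorname{Re}x>0$, and at $w=\infty$ otherwise. By (11) and the functional calculus,
$$\oint_{\mathbb T}\Big(2\big(K(z,w)^{-1}\big)_{SS}-I\Big)\frac{dw}{2\pi iw}=\nu\,\Phi(z),\qquad \Phi=\operatorname{sign}A_y . \tag{12}$$

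Fix $n$ and let $\Sigma=\bigcup_{0\le j<n}(S+je_1)$. On a large torus $G/N\Lambda$, let $y^{(a)}$ be the weights obtained by multiplying $y_e$ by $1-2a$ on $\Sigma$. The low-temperature expansion and (K1), applied to this torus, give
$$\langle\sigma_v\sigma_{v+ne_1}\rangle_N=\frac{\sum_\chi Z_\chi(y^{(1)})}{\sum_\chi Z_\chi(y)} .$$

Each $Z_\chi(y)$ is positive. Indeed, its square is a product of values of $P$ on $\mathbb T^2$, so it has no zero on the segment from $0$ to $y$.

The ratios $Z_\chi(y^{(a)})/Z_\chi(y)$ are polynomials in $a$ of bounded degree, with constant term 1. The entries of the inverse Kac–Ward matrices on the torus are Riemann sums for those of $\mathbf K^{-1}$. So, as $N\to\infty$, the squares of these ratios converge to
$$\det\big(I+2a((\mathbf K^{-1})_{\Sigma\Sigma}-I)\big).$$
Because the constant terms are 1, the four ratios themselves have a common limit. Setting $a=1$ and using (12), we get
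$$\lim_{N\to\infty}\langle\sigma_v\sigma_{v+ne_1}\rangle_N^2=\det T_n(\nu\Phi).$$

By Griffiths' inequality, the limiting torus correlation lies between the free and plus correlations. These coincide: the free energy is analytic for $\beta\ne\beta_c$ [CD, Corollary 1.2], and its differentiability implies equality of the free and wired random-cluster measures [G, Section 4.5].

Since the plus state is mixing, $\det T_n(\nu\Phi)\to M_v^4$. Both $\det\nu$ and $\det\Phi$ are $\pm1$, so (1) along even $n$ finishes the proof. ∎

## 6. Proof of Theorem 1

We need the mean-field bound of Aizenman, Barsky and Fernández [ABF]. It is usually stated for transitive graphs, so we give the adaptation of the proof in [DT].

**Lemma 12.** For fixed couplings, $M_v\ge c\,(\beta-\beta_c)^{1/2}$ for some $c>0$ and all $\beta$ slightly above $\beta_c$.

*Proof.* For a finite vertex set $Y$ containing $o$, put
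$$\phi_\beta(o,Y)=\sum_{x\in Y,\ x'\notin Y}\tanh(\beta J_{xx'})\langle\sigma_o\sigma_x\rangle_{Y,\beta}.$$
The modified Simon inequality [DT, Lemma 2.7] gives $M_o\le\phi_\beta(o,Y)\max_xM_x$.

Suppose that every orbit of vertices had a set $Y$ with $\phi_{\beta_c}<1$. The same would hold at some $\beta>\beta_c$, forcing $M\equiv0$ there. This is false, so some vertex $o$ satisfies $\phi_\beta(o,Y)\ge1$ for all $Y$ and all $\beta\ge\beta_c$.

Let $\mu_x$ be the magnetization at $x$ in the ball of radius $N$ about $o$, with free boundary conditions and external field $b>0$. The finite-volume inequality [DT, Lemma 2.6], whose proof uses no symmetry, gives
$$\partial_\beta\,\mu_o^2\ge2\Big(\min_x\frac{\mu_o}{\mu_x}\Big)\Big(\frac{1-\mu_o^2}{\beta}-\epsilon_N\Big).$$
Here $\epsilon_N=\sum J_{xx'}\langle\sigma_o;\sigma_x\rangle$, summed over the edges $xx'$ leaving the ball. As in [DT], the GHS inequality shows that $\epsilon_N$ is bounded and tends to 0 for fixed $b$.

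In infinite volume, Griffiths' inequality gives $\langle\sigma_x\rangle\ge\langle\sigma_x\sigma_{x'}\rangle\langle\sigma_{x'}\rangle$. With periodicity, this makes the magnetizations at all vertices comparable, uniformly in $\beta\ge\beta_c$ and $b$. Finite-volume magnetizations increase to the infinite-volume ones. So the minimum above has lower limit at least some $c_0>0$.

Integrate from $\beta_c$ to $\beta$, let $N\to\infty$, and then let $b\downarrow0$. This gives $M_o^2\ge2c_0(1-M_o^2)\log(\beta/\beta_c)$. Comparability transfers the bound to $v$. ∎

**Proof of (a) and (c).** By Proposition 11, the positive function $M_v=E(A_y)^{1/4}$ is analytic on the connected set $\Omega$. By Proposition 7, $M_v(y)$ is algebraic over $\mathbb Q(y)$ at every point. Lemma 6 gives (a). Part (c) follows from (3), Lemma 4(b) and the continuity of $E$.

**Proof of (b).** It remains to work near a point $y^c$ with $D(y^c)=0$. By Lemma 9 we can choose analytic coordinates $(\varepsilon,s)$ centred at $y^c$, with $\varepsilon=D(y)$. We check the hypotheses of Proposition 8.

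By Lemmas 9 and 10, $A_{0,s}(1)$ has corank 2 for small real $s$, hence also for small complex $s$. Conjugating by a matrix that is holomorphic in $s$ and independent of $z$ makes the kernel constant. This does not change $E$, and it gives hypothesis 1.

At $s=0$, the function $P(e^{i\varphi},e^{i\varphi'})$ is even in $(\varphi,\varphi')$ and equals $\varepsilon^2$ at $\varphi=\varphi'=0$. Its quadratic part is therefore $\varepsilon^2+q(\varphi,\varphi')$, with $q$ positive definite. Hypotheses 2 and 3 follow from (10) and (K2).

Proposition 8 now gives $M_v^4=\varepsilon^{1/2-2k_0}h^2$. Since $M_v\le1$ for all small real $s$ and $\varepsilon>0$, the function $h$ is divisible by $\varepsilon^{k_0}$. Thus
$$M_v^4=\varepsilon^{1/2}\,h_0(\varepsilon,s)^2$$
with $h_0$ holomorphic near $0$.

Suppose $h_0(0,0)=0$. Varying the temperature through $y^c$ would then give $M_v=O((\beta-\beta_c)^{5/8})$, contradicting Lemma 12. So $h_0(0,0)\neq0$, and $h_0^2$ is real and positive for real arguments near $0$. The function $F_v=(h_0^2)^{1/4}$ is the required analytic extension of $M_v/D^{1/8}$.

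**Return to the original lattice.** Restrict to weights that are periodic under the original lattice. Pointwise algebraicity persists, so Lemma 6 again gives (a).

The polynomials $D$ of the two lattices have the same sign. By Lemma 9, both have nonzero gradient on their common zero set, since sums of nonpositive partial derivatives cannot cancel. Their ratio is therefore positive and analytic, which gives (b). ∎

**Proof of Corollary 2.** By Lemma 9, $dD/d\beta=-2\sum_eJ_ey_e\,\partial_eD>0$ at $\beta_c$. So (b) gives the expansion, with
$$m_0=F_v(y^c)\,\big(dD/d\beta\big)^{1/8}\big|_{\beta=\beta_c}.$$
If the $J_e$ are rational, the $y_e^c$ are positive integer powers of one number, which is algebraic because $D(y^c)=0$ and $D(0)=1$. Lemma 6, applied to $F_v$, shows that $F_v(y^c)$ is algebraic. Hence so is $m_0$. ∎
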